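# Character degrees of general linear groups determine the local ring: a disproof of Onn's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Onn conjectured that the complex group algebra of $\mathrm{GL}_n(\mathfrak o/\pi^k)$ depends on the discrete valuation ring $\mathfrak o$ only through the size $q$ of its residue field. He also conjectured that its character degrees and their multiplicities are polynomials in $q$. We disprove both conjectures. For every $q>2$, the sets of character degrees of these groups determine $\mathfrak o$ up to isomorphism. More generally, the occurrence of character degrees can detect the solvability of any system of polynomial equations.

## 1. Introduction

Let $\mathfrak o$ be a complete discrete valuation ring with uniformiser $\pi$ and residue field $\mathbb F_q$ of characteristic $p$. Put $\mathfrak o_k=\mathfrak o/\pi^k$. Write $\operatorname{cd}(G)$ for the set of degrees of the irreducible complex characters of a finite group $G$.

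Bader and Onn [BO] decomposed the representations of $\mathrm{GL}_n(\mathfrak o_k)$ on Grassmannians of free submodules into irreducibles indexed by partitions, independently of $\mathfrak o$. Onn [On, §1.2] later conjectured that such uniformity holds for all representations of automorphism groups of finite $\mathfrak o$-modules; see also [Ja]. For general linear groups his conjectures are as follows.

- **Weak conjecture.** The algebra $\mathbb C[\mathrm{GL}_n(\mathfrak o_k)]$ depends only on $n$, $k$ and $q$.
- **Strong conjecture.** For fixed $n$ and $k$, the character degrees and their multiplicities are given by finitely many polynomials in $q$.

**Previous results.** Both conjectures hold for $k=1$ (Green [Gr]) and for $n=2$ (Onn [On]). The weak conjecture holds for $k=2$ (Singla [Si]) and for $n=3$, $p>3$ (Avni–Klopsch–Onn–Voll [AKOV], Onn–Prasad–Singla [OPS]). Hadas [Had] proved that the Witt ring $W_k(\mathbb F_q)$ and $\mathbb F_q[t]/t^k$ give isomorphic group algebras when $p$ is large compared with $n$ and $k$.

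The analogue for special linear groups fails for $\mathrm{SL}_2$ with $p=2$ (Hassain–Singla [HS]) and for $\mathrm{SL}_3$ with $p=3$ (Ronen [Ro]). To my knowledge, both of Onn's conjectures have remained open.

**New results.**

**Theorem A.** *Let $p\ge5$ and $k\ge6$, or $p=3$ and $k\ge18$. For all sufficiently large $n$, the group $\mathrm{GL}_n(\mathbb F_p[t]/t^k)$ has a character degree that $\mathrm{GL}_n(\mathbb Z/p^k)$ does not have.*

In fact the weak conjecture fails for every pair of non-isomorphic rings with the same $q>2$.

**Theorem B (rigidity).** *Let $\mathfrak o$ and $\mathfrak o'$ have residue field $\mathbb F_q$ with $q>2$, and let $k\ge 9j$. If $\operatorname{cd}\mathrm{GL}_n(\mathfrak o_k)=\operatorname{cd}\mathrm{GL}_n(\mathfrak o'_k)$ for infinitely many $n$, then $\mathfrak o_j\cong\mathfrak o'_j$. If equality holds for all $n$ and $k$, then $\mathfrak o\cong\mathfrak o'$.*

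**Theorem C (universality).** *Let $\Gamma$ be a finitely generated commutative ring, let $j\ge1$, and let $k\ge9j$. For every sufficiently large $n$ there is a finite set $\mathcal D\subset\mathbb Z[T]$ such that, for every $\mathfrak o$ with $q>2$,*
$$\operatorname{Hom}(\Gamma,\mathfrak o_j)\neq\emptyset\iff D(q)\in\operatorname{cd}\mathrm{GL}_n(\mathfrak o_k)\text{ for some }D\in\mathcal D.$$
*The same holds for $k\ge3j$ if $q$ is required to exceed a constant depending only on $\Gamma$.*

The strong conjecture therefore cannot be repaired by discarding small primes or by passing to residue classes.

**Corollary D.** *Let $k\ge3$. For every sufficiently large $n$ there is $D\in\mathbb Z[T]$ such that the set of primes $p$ with $D(p)\in\operatorname{cd}\mathrm{GL}_n(\mathbb Z/p^k)$ is not defined by congruence conditions, even up to finitely many primes. The same holds for $\mathbb F_p[t]/t^k$.*

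We do not estimate $n$. By [Had], it must grow with $p$ in Theorem A. We leave open the case $q=2$, the weak conjecture for $k=3,4,5$, and the strong conjecture for $k=2$.

**Method.** Section 2 assembles every irreducible character from "atoms", which carry an integer pairing $h$. Section 3 shows that one suitably chosen degree records all values of $h$ on a finite family of atoms. Sections 4 and 5 find the point–line geometry of a plane over $\mathfrak o_j$ in the pairing between atoms of $\mathrm{GL}_3$ and $\mathrm{GL}_2$. Section 6 deduces the theorems.

The descent in Section 2 is modelled on Halasi's work on algebra groups [Hal]. The regular characters of Section 4 were constructed by Hill [Hi], Stasinski–Stevens [SS] and Krakovski–Onn–Singla [KOS]; we rederive what we need. Encoding equations by configurations goes back to von Staudt and Mnëv [Mn], and Belkale and Brosnan [BB] used it to refute a polynomiality conjecture.

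**Conventions.** Throughout, $q>2$ and $R=\mathfrak o_k$. The valuation on $\mathfrak o_k$ is $\operatorname{val}$, with $\operatorname{val}0=k$. For $\chi\in\operatorname{Irr}(G)$ put $\operatorname{cod}\chi=|G|/\chi(1)$. This number is unchanged by irreducible induction.

## 2. Clifford theory inside rings

### 2.1. Stages

A *stage* is a triple $(\mathcal A,Z,\zeta)$. Here $\mathcal A$ is a unital $R$-subalgebra of $M_n(R)$, $Z$ is an ideal contained in $J=\operatorname{rad}\mathcal A$, and $\zeta$ is a linear character of $1+Z$ satisfying
$$\zeta(1+ay)=\zeta(1+ya)\qquad(a\in\mathcal A,\ y\in Z).\tag{1}$$
This is Vaserstein's relation from algebraic $K$-theory. It implies that $\zeta$ is $\mathcal A^\times$-invariant.

A *step* consists of an ideal $I$ with $Z\subseteq I\subseteq J$ and a linear character $\zeta'$ of $1+I$ extending $\zeta$. Put
$$\mathcal A'=\{a\in\mathcal A:\ \zeta'(1+ay)=\zeta'(1+ya)\text{ for all }y\in I\}.$$

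**Lemma 2.1.** *The triple $(\mathcal A',I,\zeta')$ is a stage, and $\mathcal A'^\times$ is the stabiliser of $\zeta'$ in $\mathcal A^\times$. If $e,f\in\mathcal A'$ are idempotents and $a\in e\mathcal Af$, the condition defining $\mathcal A'$ need only be tested on $y\in fIe$.*

*Proof.* The set $\mathcal A'$ contains $R$ and is closed under products. Put $y'=y(1+ay)^{-1}=(1+ya)^{-1}y$. Then
$$1+(a+b)y=(1+by')(1+ay),\qquad 1+y(a+b)=(1+ya)(1+y'b),$$
so $\mathcal A'$ is closed under sums. For a unit $a$ we have $a(1+ya)a^{-1}=1+ay$, which identifies the stabiliser. In particular $1+I\subseteq\mathcal A'$.

Finally, for $a\in e\mathcal Af$, the conditions on $e$ and $f$ give $\zeta'(1+ay)=\zeta'(1+a\,fye)$ and $\zeta'(1+ya)=\zeta'(1+fye\,a)$. ∎

A *chain* is a sequence of steps starting at $(M_n(R),0,1)$. By the Clifford correspondence, at the end of a chain every irreducible character of $\mathcal A^\times$ over $\zeta$ induces irreducibly to $\mathrm{GL}_n(R)$. A stage is *terminal* if $J^2\subseteq Z$ and the pairing $\zeta([1+a,1+b])$ on $J/Z$ is nondegenerate.

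**Lemma 2.2.** *A non-terminal stage has an ideal $I$ with $Z\subsetneq I\subseteq J$, $I^2\subseteq Z$, and $(1+I)/\ker\zeta$ abelian. If $J^2\subseteq Z$, the commutator pairing equals*
$$\langle a,b\rangle=\zeta(1+ab)/\zeta(1+ba),$$
*and $\langle ca,b\rangle=\langle a,bc\rangle$ for $c\in\mathcal A$.*

*Proof.* Let $s\ge1$ be minimal with $J^{s+1}\subseteq Z$, and put $I=Z+J^s$. Then $\zeta([\cdot,\cdot])$ is a bicharacter on $(1+J)\times(1+I)$, trivial on $1+Z$ in either variable.

For $a\in J$ and $y\in I$, put $y'=y(1+a)^{-1}$ and $y''=y'(1+y')^{-1}$. Then
$$[1+a,1+y]=(1+ay'')(1+y')(1+y''a)^{-1}(1+y')^{-1}.$$
The map $y\mapsto y''$ permutes each coset of $Z$ in $I$. Hence $\zeta([1+a,1+y])=\langle a,y\rangle$.

For $b,c\in J$, relation (1) gives $\zeta(1+bcy)=\zeta(1+cyb)=\zeta(1+ybc)$. The elements $1+bc$ generate $1+J^2$, so $I$ has the required properties if $s\ge2$.

If $s=1$, relation (1) gives $\langle ca,b\rangle=\langle a,bc\rangle$. The radical of the pairing is therefore an ideal, and we take it as $I$. ∎

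It follows that every $\chi\in\operatorname{Irr}\mathrm{GL}_n(R)$ is induced from the terminal stage of some chain. Let $e$ be an idempotent of that stage. The corners $(e\mathcal Ae,eZe,\zeta)$ of the successive stages form a chain for $eM_n(R)e$ by Lemma 2.1, and this chain ends in a terminal stage by Lemma 2.2.

**Lemma 2.3.** *At a terminal stage, the irreducible characters $\chi$ of $\mathcal A^\times$ over $\zeta$ correspond to the irreducible characters $\rho$ of $(\mathcal A/J)^\times$, with*
$$\operatorname{cod}\chi=(|J||Z|)^{1/2}\operatorname{cod}\rho.$$

*Proof.* There is a unique irreducible character $\theta$ of $1+J$ over $\zeta$, and its degree is $|J/Z|^{1/2}$. By Gallagher's theorem it suffices to extend $\theta$ to $\mathcal A^\times$. An invariant irreducible character of a normal $p$-subgroup extends to the whole group if it extends to a Sylow $p$-subgroup [Is, 8.16 and 11.31].

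Write $1=\sum e_a$ with orthogonal primitive idempotents, and put $\mathcal A_{ab}=e_a\mathcal Ae_b$, and similarly for ideals. Let $U=1+\sum_{a<b}\mathcal A_{ab}$. Then $P=U(1+J)$ is a Sylow $p$-subgroup.

By (1), $\zeta$ is trivial on $1+Z_{ab}$ for $a\ne b$. So it extends to a character of $U(1+Z)$ that is trivial on $U$. This extension is invariant in $H=U(1+Z)\prod_a(1+J_{aa})$. An irreducible character of $H$ over it has degree at most $\prod_a|J_{aa}/Z_{aa}|^{1/2}$. Moreover $[P:H]\le\prod_{a>b}|J_{ab}/Z_{ab}|$.

The groups $J_{ab}/Z_{ab}$ and $J_{ba}/Z_{ba}$ are dual. Induction to $P$ therefore gives a character over $\zeta$ of degree at most $\theta(1)$. It must extend $\theta$. ∎

We use Green's theorem ([Gr]; [Mac, IV.6]) in the following form. The irreducible characters of $\mathrm{GL}_M(\mathbb F_Q)$ correspond to families of partitions $\lambda_\phi$, indexed by the monic irreducible polynomials $\phi\neq t$, with $\sum|\lambda_\phi|\deg\phi=M$. The value of $\operatorname{cod}$ is
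$$Q^{\binom M2}\prod_\phi Q^{-n(\lambda_\phi)\deg\phi}H_{\lambda_\phi}(Q^{\deg\phi}).$$
Here $n(\lambda)=\sum_i(i-1)\lambda_i$, and $H_\lambda(T)=\prod(T^t-1)$, where $t$ runs over the hook lengths of $\lambda$.

A primitive idempotent belonging to a simple factor $M_M(\mathbb F_{q^c})$ of $\mathcal A/J$ has rank $cd$ in $M_n(R)$, for some positive integer $d$. To each nonempty $\lambda_\phi$ of this factor attach the *piece* $(w,\lambda_\phi,d)$, of *weight* $w=c\deg\phi$. Taking all pieces of $\chi$, we obtain
$$n=\sum w|\lambda|d,\qquad(\operatorname{cod}\chi)_{p'}=\prod H_\lambda(q^w).\tag{2}$$

### 2.2. Atoms and their pairing

An *atom of rank $d$* is an irreducible character $X$ of $\mathrm{GL}_d(R)$ that is trivial on the scalar group $\mu_{q-1}$ and has $(\operatorname{cod}X)_{p'}=q-1$. Since $q>2$, formula (2) shows that any terminal stage inducing an atom has $\mathcal A/J=\mathbb F_q$.

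Call an idempotent $e$ of a terminal stage *split* if $e\mathcal Ae/eJe=\mathbb F_q$. Its corner chain then induces a unique atom $X_e$. Conjugate idempotents of $\mathcal A$ give the same atom.

Let $e,f$ be idempotents of any stage, and let $X,Y$ be irreducible characters of $(e\mathcal Ae)^\times$ and $(f\mathcal Af)^\times$. Define
$$S(X,Y)=\sum_{\substack{u\in e\mathcal Af,\ v\in f\mathcal Ae\\ uv\text{ nilpotent}}}\frac{X(1+uv)\,\overline{Y(1+vu)}}{X(1)\,Y(1)}.$$
Taking $\mathcal A=M_n(R)$ defines $S(X,Y)$ for any two atoms.

**Lemma 2.4.** *Consider a step with $e,f\in\mathcal A'$. If $X,Y$ lie over $\zeta'$, with Clifford correspondents $X',Y'$, then $S(X,Y)=S(X',Y')$.*

*Proof.* Regard $X$ and $Y$ as representations. The operator $\sum X(1+uv)\otimes Y(1+vu)^{-1}$ commutes with both groups, so it is the scalar $S(X,Y)$. Compress it to $X'\otimes Y'$, the tensor product of the two $\zeta'$-eigenspaces.

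Fix $u$, and let $y\in fIe$. The substitution $v\mapsto v+y+vuy$ permutes the allowed $v$. It multiplies $1+uv$ on the right by $1+uy$, and $1+vu$ on the right by $1+yu$. So it multiplies the compressed sum over $v$ by $\zeta'(1+uy)/\zeta'(1+yu)$. By Lemma 2.1 this sum vanishes unless $u\in\mathcal A'$. The same argument with $u$ and $v$ exchanged restricts $v$ to $\mathcal A'$. ∎

Let $e,f$ be split idempotents of a terminal stage. If they are not conjugate, then $e\mathcal Af\subseteq J$, and the summands at that stage are $\langle u,v\rangle$. Thus
$$S(X_e,X_f)=|e\mathcal Af|\,|fZe|.$$
If $e=f$, the terms with $u,v\in J$ contribute $|eJe||eZe|$. Each unit $u$ contributes $|eZe|$, because $1+uv$ and $1+vu$ are then conjugate. So does each unit $v$. Thus
$$S(X_e,X_e)=(2-q^{-1})\,|e\mathcal Ae|\,|eZe|.$$
The first expression is a power of $q$ and the second is not. Hence $X_e=X_f$ exactly when $e$ and $f$ are conjugate.

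**Proposition 2.5.** *Let $X_1,\dots,X_r$ be distinct atoms of ranks $d_i$, and let $n=\sum M_id_i$ with $M_i\ge1$. Some chain ends in a terminal stage with $\mathcal A/J=\prod M_{M_i}(\mathbb F_q)$, whose $i$-th factor has atom $X_i$.*

*Proof.* Split $R^n$ into $M_i$ blocks of rank $d_i$ for each $i$, with block idempotents $e_a$. We construct a chain in which every $e_a$ survives, and in which the atom assigned to block $a$ is always induced from a character $X'_a$ of $\mathcal A_{aa}^\times$ over $\zeta$.

At a non-terminal stage take $I$ from Lemma 2.2. The group $(1+I)/\ker\zeta$ is abelian, and $(1+I)/(1+Z)=\bigoplus I_{ab}/Z_{ab}$. So an extension $\zeta'$ may be prescribed independently on the subgroups $1+I_{ab}$. Take it to be trivial for $a\ne b$, and a constituent of $X'_a$ for $a=b$. Then
$$\zeta'(1+e_ay)=\zeta'(1+e_aye_a)=\zeta'(1+ye_a),$$
so $e_a\in\mathcal A'$. Replace $X'_a$ by its Clifford correspondent.

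The process stops because $Z$ grows. At the end each $e_a$ is split, because its corner induces an atom. The preceding remark determines which $e_a$ are conjugate. ∎

For atoms $X,Y$ of ranks $d,d'$ we may therefore define
$$h(X,Y)=\lfloor\log_qS(X,Y)\rfloor-kdd'.$$
This integer is symmetric in $X,Y$, and $|h(X,Y)|\le kdd'$. It is unchanged if both atoms are twisted by $a\circ\det$, where $a$ is an atom of rank one. We write this twist as $X\otimes a$.

Suppose all pieces $(1,\lambda_i,d_i)$ of $\chi$ have weight one. Let $M_i=|\lambda_i|$, and let $X_i$ be the atom of the factor carrying $\lambda_i$. Decomposing $J$ and $Z$ by primitive idempotents in Lemma 2.3 gives
$$\log_q(\operatorname{cod}\chi)_p=\frac12\sum_{i,l}M_iM_l\bigl(kd_id_l+h(X_i,X_l)\bigr)-\frac12\sum_iM_i-\sum_in(\lambda_i).\tag{3}$$
In particular, an atom of rank $d$ has $\operatorname{cod}X=(q-1)q^{(kd^2+h(X,X)-1)/2}$.

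## 3. Reading the pairing from one degree

Fix $d_1,\dots,d_r\in\{1,2,3\}$ with $d_1=d_2=1$. Choose algebraically independent $\xi_1,\dots,\xi_r\in(1,2)$, and $0<\sigma<\frac12$ with $|\xi_i-\xi_l|>2\sigma$ for $i\ne l$. Put $C=13r/\sigma$. Fix an integer $s$ that is large in terms of $r$ and $C$. Put $s_1=s+1$, and $s_i=s$ for $i>1$.

For large $n$, put $N=n/\sum s_id_i\xi_i$. Since $s_1$ and $s_2$ are coprime, we can choose integers $b_i=\xi_iN+O(1)$ with $\sum s_id_ib_i=n$. Write $s_i\times b_i$ for the partition with $s_i$ rows of length $b_i$.

**Lemma 3.1.** *The following holds for all large $n$, uniformly in $q>2$. If a family of pieces satisfies*
$$\sum w|\lambda|d=n,\qquad\prod H_\lambda(q^w)=\prod_iH_{s_i\times b_i}(q),$$
*then it is the family $(1,s_i\times b_i,d_i)$, up to transposing partitions.*

*Proof.* Let $\mu(t)$ count the hooks of length $t$ in the rectangles. Let $\mu'(t)$ count the boxes of the given pieces for which $w$ times the hook length is $t$.

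By Zsigmondy's theorem, for $t\ge3$ the number $q^t-1$ has a prime factor dividing no $q^{t'}-1$ with $t'<t$. Descending induction gives $\mu'(t)=\mu(t)$ for $t\ge3$. Hence
$$\mu'(1)+\kappa\mu'(2)=r+2r\kappa,\qquad\kappa=\frac{\log(q^2-1)}{\log(q-1)}\in[2,3].\tag{4}$$
In particular $\mu'(1)+\mu'(2)\le7r$, and $\mu'$ is bounded. Write $\mu'=\mu_1+\mu_2$, where $\mu_1$ comes from the pieces of weight one.

*Step 1: the partitions of weight one.* They have at most $7r$ corners in total. A diagram with $c$ corners is cut by a $c\times c$ grid into rectangles, within which hook lengths are constant along antidiagonals. Since $\mu'$ is bounded, the Durfee squares are bounded.

A partition with Frobenius coordinates $(\alpha_a\mid\beta_a)$ has the following hook lengths:

- the numbers $\alpha_a+\beta_b+1$;
- for each $a$, the set $[1,\alpha_a]\setminus\{\alpha_a-\alpha_b:b>a\}$;
- the analogous sets for $\beta$.

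So $\mu_1$ differs at only $O(1)$ points from $\sum_{u\in U}1_{[1,u]}$, where $U$ is the multiset of all Frobenius coordinates and $|U|=O(1)$. Thus $\mu_2$ is a bounded step function with $O(1)$ steps.

*Step 2: higher weights are negligible.* Fix $W$. A box counted by $\mu_2$ at an integer with no prime factor $\le W$ has weight greater than $W$. There are at most $n/W$ such boxes. Therefore
$$\|\mu_2\|_1\prod_{\ell\le W\text{ prime}}(1-\ell^{-1})\le n/W+O_W(1).$$
Letting $W$ grow gives $\|\mu_2\|_1=o(N)$. So $U$ consists of $s_i$ numbers $b_i+o(N)$ for each $i$, together with numbers that are $o(N)$.

*Step 3: short hooks.* Divide the $s_i$ coordinates near $b_i$ into *clusters*, according to their partition and to whether they are arms or legs. Put $L=\lfloor\sigma N\rfloor$. For $t\le L$, a cluster $K$ supplies $\#\{u\in K:u-t\notin K\}$ hooks of length $t$. In total it supplies $|K|L-\binom{|K|}2$ hooks of length at most $L$. On the other hand,
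$$\sum_{t\le L}\mu'(t)\le\sum_i\Bigl(s_iL-\binom{s_i}2\Bigr)+7r.$$
Splitting a cluster of size $s_i$ increases its contribution by at least $s-1>7r$. So there is exactly one cluster for each $i$.

Each cluster supplies a hook of length 1. It contains numbers of both parities, since otherwise it would supply $s_i>7r$ such hooks. So it also supplies at least two hooks of length 2. Equation (4) now forces $\mu'=\mu$, and each cluster consists of consecutive integers.

The clusters consequently account for all of $\mu'$ on $[1,L]$. So the weight-one partitions have no further corners, and every other piece has weight greater than $L$. In particular $\|\mu_2\|_1\le n/L\le Cs$.

*Step 4: one cluster in each partition.* A partition with an arm cluster and a leg cluster would have a hook longer than $2N$, which is impossible. So each weight-one partition is, up to transposition, a stack of rectangles $s_i\times(b_i+o(N))$.

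If two rectangles lay in one stack, the differences between their rows would remove at least $s^2$ hooks from the range $(L,N]$. This would give $\|\mu_2\|_1\ge s^2>Cs$. Thus the weight-one partitions are rectangles $s_i\times(b_i-\epsilon_i)$, with $\epsilon_i=o(N)$.

*Step 5: the size equation.* Comparing hooks near $b_i$ gives $0\le\epsilon_i\le C$. It also shows that $\mu_2$ consists of the numbers $b_i+t-u$ with $0\le t<s_i$ and $0\le u<\epsilon_i$. These lie in $(N,2N)$, so every piece of higher weight is a single box.

Write $d_i'$ and $d_{itu}$ for the third entries of the pieces. They are bounded positive integers, and
$$\sum_i\Bigl(d_i's_i(b_i-\epsilon_i)+\sum_{t,u}d_{itu}(b_i+t-u)\Bigr)=\sum_id_is_ib_i.$$
Linear independence of the $\xi_i$ gives $d_i's_i+\sum_{t,u}d_{itu}=d_is_i$ for each $i$. The remaining terms give
$$\sum_{i,t,u}d_{itu}\,t=\sum_i\Bigl(d_i's_i\epsilon_i+\sum_{t,u}d_{itu}\,u\Bigr)\le3rC(s+1).$$
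If some $\epsilon_i$ were positive, the left side would be at least $\binom s2$, which is too large. So all $\epsilon_i=0$ and $d_i'=d_i$. ∎

**Theorem 3.2.** *Fix $k$ and $(d_i)$ as above. Let $(h_{il})$ be the matrix of $h$ on distinct atoms of ranks $d_i$ over some ring $\mathfrak o_k$, and assume $h_{ii}=kd_i-1$. For each large $n$ there is $D\in\mathbb Z[T]$ such that, for every $\mathfrak o$ with $q>2$:*

1. *If distinct atoms over $\mathfrak o_k$ realise $(d_i)$ and $(h_{il})$, then $D(q)\in\operatorname{cd}\mathrm{GL}_n(\mathfrak o_k)$.*
2. *If $D(q)\in\operatorname{cd}\mathrm{GL}_n(\mathfrak o_k)$, then some atoms over $\mathfrak o_k$, not necessarily distinct, realise $(d_i)$ and $(h_{il})$.*

*Proof.* Apply Proposition 2.5 with $M_i=s_ib_i$. On the $i$-th factor take the unipotent character of shape $s_i\times b_i$. By (2) and (3), the resulting degree is a fixed expression $D(q)$. It is the product of the polynomial $\prod_{t\le n}(q^t-1)/\prod_iH_{s_i\times b_i}(q)$ and a power of $q$. The exponent is an integer because $kd_i^2+h_{ii}$ is odd. It is nonnegative because the degree occurs for some $q$. This proves the first assertion.

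Conversely, let $\chi$ have degree $D(q)$. Lemma 3.1 determines its pieces. Let $h'_{il}$ be the values of $h$ on their atoms; these are bounded independently of $n$ and $q$. Comparing the terms of order $N^2$ in (3) gives, for large $n$,
$$\sum_{i,l}s_is_l\,\xi_i\xi_l\,(h'_{il}-h_{il})=\sum_{i\text{ transposed}}s_i\xi_i^2.$$
By algebraic independence, $h'_{il}=h_{il}$ for $i\ne l$, and $s_i(h'_{ii}-h_{ii})\in\{0,1\}$. Hence $h'=h$. ∎

## 4. Regular atoms

Assume $k\ge2$. Put $m=\lfloor k/2\rfloor$, $m'=\lceil k/2\rceil$, $K_i=1+\pi^iM_d(R)$ and $\Lambda=R[[x]]$. Fix an additive character $\psi$ of $R$ that is nontrivial on $\pi^{k-1}R$, and put $\psi_A(1+y)=\psi(\operatorname{tr}Ay)$. The *residue* of an irreducible character is the similarity class of those $\bar A\in M_d(\mathbb F_q)$ for which $\psi_A$ occurs in its restriction to $K_{k-1}$.

Let $\bar A$ be nilpotent, and filter $\mathbb F_q^d$ by the images of its powers. For odd $k$, let $\mathfrak B$ consist of the matrices whose reductions preserve this filtration. Let $\mathfrak N$ consist of those whose reductions map each term into the next. For even $k$, let $\mathfrak B=\mathfrak N=M_d(R)$.

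Put $I=\pi^m\mathfrak B$. Its annihilator under the trace form is $I^\perp=\pi^m\mathfrak N$, and $\psi_A$ is a character of $1+I$. Every irreducible character with residue $\bar A$ contains $\psi_A|_{1+I}$ for some lift $A$. The two steps with ideals $\pi^{k-1}M_d(R)$ and $I$ lead to the stage
$$(\mathcal C,I,\psi_A),\qquad\mathcal C=\{u:[A,u]\in I^\perp\}.$$

We need two facts. The first is
$$\mathcal C\cap\pi^mM_d(R)=I.\tag{5}$$
This is clear for even $k$. For odd $k$, split the filtration by a Jordan basis. Then $\operatorname{ad}\bar A$ has degree one and is injective in negative degrees, which gives (5).

For the second, let $\xi\in I^\perp$, and let $f$ and $f+\Delta$ be the characteristic polynomials of $A$ and $A+\xi$. Then $\Delta\equiv0\pmod{\pi^{m'}}$, and for $\phi\in\Lambda^\times$,
$$\psi_A\bigl(\phi(A)^{-1}\phi(A+\xi)\bigr)=\psi\Bigl(-\operatorname{Res}\frac{x\phi'\Delta}{\phi f}\Bigr).\tag{6}$$
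Here $\operatorname{Res}$ is the coefficient of $x^{-1}$ in $R((x))$.

To prove this, note that terms of degree at least two in $\xi$ contribute nothing to the traces and determinants involved. For odd $k$ the reason is that $\mathfrak N$ is strictly triangular modulo $\pi$. Hence $\Delta/f=-\operatorname{tr}((x-A)^{-1}\xi)$, and the left side of (6) is $\psi(\operatorname{tr}(A\phi(A)^{-1}\phi'(A)\xi))$. Both assertions follow.

### 4.1. Parameters

Call an atom *regular* if its residue is a single nilpotent Jordan block. In that case $A$ is multiplication by $x$ on $\Lambda/f$, where $f$ is monic and $f\equiv x^d\pmod\pi$. By (5), $\mathcal C=R[A]+I$. So all irreducible characters of $\mathcal C^\times$ over $\psi_A$ are linear.

A regular atom is thus given by a pair $[f,\theta]$. Here $\theta$ is a character of $(\Lambda/f)^\times$, trivial on $\mu_{q-1}$, with
$$\theta(1+y)=\psi\bigl(\operatorname{tr}_{\Lambda/f}(xy)\bigr)\qquad(y\in\pi^m\Lambda).\tag{7}$$
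Every such pair gives an atom $X$. It has $\operatorname{cod}X=|\mathcal C^\times|=(1-q^{-1})q^{k(d^2+d)/2}$, so $h(X,X)=kd-1$.

By the Clifford correspondence and (6), the other parameters of the same atom are exactly
$$\Bigl[f+\Delta,\ \phi\mapsto\theta(\phi)\,\psi\Bigl(-\operatorname{Res}\frac{x\phi'\Delta}{\phi f}\Bigr)\Bigr],\qquad\Delta\equiv0\ (\mathrm{mod}\ \pi^{m'}),\quad\deg\Delta<d.\tag{8}$$
Consequently
$$[f,\theta]*[g,\theta']=[fg,\theta\theta']$$
is a well-defined commutative and associative product on regular atoms. It multiplies central characters.

Twisting by a regular atom $a=[x-\alpha,a]$ of rank one replaces $A$ by $A+\alpha$. It replaces $\theta$ by $\phi\mapsto\theta(\phi(x+\alpha))\,a(\det\phi(A+\alpha))$. So twisting respects $*$.

**Lemma 4.1.** *An atom $X$ of rank $d\le3$ with $h(X,X)=kd-1$ is a twist of a regular atom.*

*Proof.* We show by induction on $k$ that $\operatorname{cod}X\ge(1-q^{-1})q^{k(d^2+d)/2}$, with equality only for twists of regular atoms. We may assume $d\ge2$. For $k=1$ there are no such atoms, by Green's formula.

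Let $\psi_A$ occur in $X|_{K_{m'}}$, with stabiliser $H$. Let $H_0$ be the $p'$-part of $R[A]^\times$. Then $H_0K_m$ is normal in $H$. For odd $k$, an irreducible character of $K_m$ over $\psi_A$ is determined by an extension of $\psi_A$ to the radical $1+\pi^m\{y:[\bar A,\bar y]=0\}$ of the commutator pairing. The group $H_0$ fixes $\psi_A$ and acts trivially on this radical modulo $K_{m'}$. By coprimality it fixes every extension.

So for either parity, the irreducible characters of $H_0K_m$ over $\psi_A$ have $p$-power degree. Hence $|H_0|$ divides $\operatorname{cod}X$, and so divides $q-1$. This forces $\bar A$ to be a scalar plus a nilpotent matrix. After twisting, it is nilpotent.

If $\bar A=0$, then $X$ is inflated from $\mathfrak o_{k-1}$. Inflation multiplies $\operatorname{cod}$ by $q^{d^2}$, so induction gives strict inequality.

It remains to treat $d=3$ with $\bar A$ of rank one. Apply (6) to $A+\xi=gAg^{-1}$, with $g\in\mathcal C^\times$. It shows that $H_1=R[A]^\times(1+I)$ acts by scalars on the Clifford correspondent of $X$. Therefore $(\operatorname{cod}X)^2\ge|\mathcal C^\times||H_1|$.

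Let $i\in[1,m]$ be maximal such that $A$ satisfies a monic quadratic $Q$ modulo $\pi^i$. Then
$$|H_1|=(1-q^{-1})\,|I|\,q^{3m-i}.$$
The ring $\mathfrak o_i[x]/Q$ is self-injective. So $\mathfrak o_i^3$ is the direct sum of $\mathfrak o_i[x]/Q$ and a module of rank one over $\mathfrak o_i$. Its endomorphism ring has length $5i$. Thus, for a lift of $A$ to $\mathfrak o$, the map $\operatorname{ad}A$ has five elementary divisors divisible by $\pi^i$, at least three of them zero. Since $\mathcal C=[A,I]^\perp$, formula (5) gives
$$|\mathcal C||I|=q^{9k}\,\#\{y\in\pi^mM_3(R):[A,y]=0\}\ge q^{9k+3m'+2i}.$$
Also $|\mathcal C^\times|\ge(1-q^{-1})^2|\mathcal C|$, because the centraliser of $\bar A$ has semisimple quotient $\mathbb F_q^2$. Hence
$$(\operatorname{cod}X)^2\ge(1-q^{-1})^3q^{12k+i}>(1-q^{-1})^2q^{12k}.\qquad∎$$

### 4.2. Divisibility

**Lemma 4.2.** *Let $Y=[f,\theta_Y]$ and $X=[g,\theta_X]$ have ranks $d<d'$.*

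1. *If $g=fr$, then $h(Y,X)$ is the length of $\mathfrak c/f\Lambda$, where*
$$\mathfrak c=\{a\in\Lambda:\theta_X=\theta_Y\text{ on }1+ar\Lambda\}.$$
2. *We have $h(Y,X)=kd$ if and only if $X=Y*Y'$ for some regular atom $Y'$.*

*Proof.* Let $A$ and $B$ be the matrices for $g$ and $f$. By Lemma 2.4 we can compute $S(X,Y)$ at the stage $\mathcal C$ of $A\oplus B$. Counting entries in its off-diagonal blocks gives
$$|I_{12}||I_{21}|=q^{kdd'+(k-2m)d}.$$
By (5), $\mathcal C_{12}/I_{12}$ and $\mathcal C_{21}/I_{21}$ embed in the groups of $\Lambda$-linear maps between $\Lambda/(f,\pi^m)$ and $\Lambda/(g,\pi^m)$. These modules are cyclic and self-dual, so each group has order at most $q^{md}$. The substitutions in Lemma 2.4 show that the summand depends only on the cosets of $u$ and $v$ modulo $I$.

If $g=fr$, both bounds are attained. The cosets are represented by multiplication by $ar$, from $\Lambda/f$ to $\Lambda/g$, and multiplication by $b$ in the other direction. So $S(X,Y)$ is $q^{kdd'+kd}$ times the average of $(\theta_X/\theta_Y)(1+abr)$ over $a,b\in\Lambda/f$. Averaging first over $b$ proves the first assertion. It also proves the "if" part of the second.

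Suppose $h(Y,X)=kd$. Then the bounds must be attained. So there is a surjective $R$-linear map $v:\Lambda/g\to\Lambda/f$ with $\xi=Bv-vA\in I^\perp$. Modulo $\pi^{m'}$ we have
$$g(B)v=g(B)v-vg(A)\equiv\sum_{a+b=d'-1}B^a\xi A^b\equiv0.$$
For odd $k$, the last congruence holds because each term is $\pi^m$ times a map that shifts the filtration by $d'$. Hence $f$ divides $g$ modulo $\pi^{m'}$. By (8) we may assume $g=fr$. Then $\mathfrak c=\Lambda$, and $Y'=[r,\theta_X/\theta_Y]$ is a regular atom with $X=Y*Y'$. ∎

### 4.3. Pairing with rank one

Let $\mathbf 1$ be the trivial atom of rank one. For an atom $a$ of rank one, put $\nu(a)=k-\operatorname{cond}(a)$, where $\operatorname{cond}$ is the conductor exponent. Thus $\nu(\mathbf 1)=k$. Direct summation gives $h(\mathbf 1,a)=\nu(a)$ for $a\ne\mathbf 1$. For atoms of higher rank put $\nu(X)=h(\mathbf 1,X)$.

Every regular atom $a$ of rank one has a *sharp parameter* $\alpha$. By this we mean that $\operatorname{val}\alpha=\nu(a)$ and
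$$a(1+y)=\psi(\alpha y)\quad\text{whenever }y\in\pi R\text{ and }\alpha y^2=0.$$
Conversely, $0$ and every element of $\pi R\setminus\pi^{k-1}R$ occur as sharp parameters.

**Lemma 4.3.**

1. *If an atom $X$ has invertible residue, then $\nu(X)=0$. If $X=[f,\theta]$ and $\operatorname{val}f(0)<m'$, then $\nu(X)=\operatorname{val}f(0)$.*
2. *If $X=[xr,\theta]$ has rank at least two, put $\kappa_X(y)=\theta(1+yr)$ for $y\in R$. Then $k-\nu(X)$ is the least $c$ such that $\kappa_X=1$ on $\pi^cR$.*
3. *If $Y$ and $z$ are regular and $z$ has rank one, then $\nu(Y*z)=\min(k,\nu(Y)+\nu(z))$.*

*Proof.* (1) Apply the scalar operator $\sum_{u,v}X(1+uv)$ to a $\psi_A$-eigenvector for $K_{m'}$. In the regular case take an eigenvector for $1+I$. For a fixed column $u$, the sum over $v$ is a multiple of the projection onto the vectors fixed by the group $\{1+uv:vu\in\pi R\}$.

Write $u=\pi^iu_1$ with $u_1$ unimodular, and suppose $i<m'$. This group contains $1+\pi^{m'}u_1v$ for every row $v$. So the projection kills our vector unless $Au_1\equiv0\pmod{\pi^m}$. If that congruence holds in the regular case with $k$ odd, the group also contains the elements $1+\pi^mu_1v$ of $1+I$. Then we need $Au_1\equiv0\pmod{\pi^{m'}}$. In every case the hypothesis on $\det A$ excludes the required congruence.

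So only $u\in\pi^{m'}R^d$ contribute. The sum is $q^{kd}|\ker A|=q^{kd+\operatorname{val}\det A}$.

(2) This is Lemma 4.2(1) with $Y=\mathbf 1$.

(3) Let $\beta$ be a sharp parameter of $z$. Write $Y=[f,\theta]$, with $f=xr+f_0$ of degree $d$. If $d=1$, use a sharp parameter. If $d\ge2$, use (8) to arrange that $f_0=0$ or $\operatorname{val}f_0<m'$. We have
$$(x-\beta)f=xr_1+c,\qquad r_1=f-\beta r,\quad c=-\beta f_0.$$
If $\operatorname{val}c<m'$, the claim follows from part (1). Otherwise use (8) to replace this polynomial by $xr_1$. Since $c^2=0$ and $\operatorname{Res}\frac{yr_1'}{r_1(1+yr_1)}=dy$, we get
$$\kappa_{Y*z}(y)=\theta(1-y\beta r)\;z(1+yf_0)\;\psi(dyc).\tag{9}$$
If $d\ge2$ and $f_0=0$, this equals $\kappa_Y(-\beta y)$, and the claim follows from part (2).

In the remaining cases $\operatorname{val}f_0=\nu(Y)$. Suppose $yc\in\pi^{k-1}R$. The first factor in (9) is then $\psi(-dyc)$. For $d=1$ this follows from sharpness, and for $d\ge2$ from (7), because $y\beta\in\pi^mR$. The second factor is $\psi(-yc)$. So $\kappa_{Y*z}(y)=\psi(-yc)$ for these $y$, and $\nu(Y*z)=\operatorname{val}c$. ∎

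Twisting part (3) gives, for every regular $a$ of rank one,
$$h(a,Y*z)=\min\bigl(k,\ \nu(Y\otimes a^{-1})+\nu(z/a)\bigr).\tag{10}$$

## 5. A plane among the atoms

Fix $j\ge1$ with $k\ge3j$. Let $U_i$ be the group of rank-one atoms with $\nu\ge i$.

Call two atoms $[f,\theta]$ and $[f,\theta']$ of rank at least two *close* if $\theta=\theta'$ on $1+\pi^j\Lambda$. Closeness is preserved by (8) and by twisting. By Lemma 4.3, close atoms have the same value of $\min(h(a,\cdot),k-j)$ for every regular $a$ of rank one.

For $w\in\pi^{k-j}R$ put $\eta_w(\phi)=\psi(-w\,\phi'(0)/\phi(0))$. If $X=[f,\theta]$ has rank $d\ge2$ and $f\equiv x^d\pmod{\pi^j}$, then $X\eta_w=[f,\theta\eta_w]$ is an atom close to $X$. This operation commutes with $*$-multiplication by, and with twisting by, elements of $U_j$.

Let $\epsilon\in U_{k-2j}$ and $\tau\in U_j$ have sharp parameters $\alpha$ and $\beta$. Put $\{\epsilon,\tau\}=\alpha\beta\in\pi^{k-j}R$. Since $\alpha\beta^2=\alpha^2\beta=0$, we have
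$$\psi(y\{\epsilon,\tau\})=\epsilon(1+y\beta)=\tau(1+y\alpha)\qquad(y\in R).$$
So the symbol is well defined and biadditive. Formula (9) gives $\kappa_{\epsilon*\tau}(y)=\psi(-y\{\epsilon,\tau\})$ for all $y$. An atom with polynomial $x(x-u)$ is determined by its central character and its function $\kappa$. Therefore
$$\epsilon*\tau=(\mathbf 1*\epsilon\tau)\,\eta_{\{\epsilon,\tau\}}.\tag{11}$$

For $\rho\in U_j$ and $w,e\in\pi^{k-j}R$ define
$$Y_\rho(\epsilon,w)=(\rho*\epsilon)\,\eta_{w+\{\epsilon,\epsilon\}},\qquad X_\rho(\tau,e)=(\rho*\mathbf 1*\tau)\,\eta_e.$$
By (11),
$$X_\rho(\tau,e)=\bigl(Y_\rho(\epsilon,w)*(\tau/\epsilon)\bigr)\eta_c,\qquad c=e-w-\{\epsilon,\tau\}.$$
In Lemma 4.2(1) the ideal $\mathfrak c$ is then $\{a:c\,a(0)=0\}$. Hence
$$h\bigl(Y_\rho(\epsilon,w),X_\rho(\tau,e)\bigr)=k+\operatorname{val}\bigl(e-w-\{\epsilon,\tau\}\bigr).\tag{12}$$

Now consider *points* $(t,e)\in\mathfrak o_j^2$ and *lines* $(\delta,w)\in\mathfrak o_j^2$, incident when $e=w+\delta t$. Choose $\tau$ and $\epsilon$ with sharp parameters lifting $\pi^jt$ and $\pi^{k-2j}\delta$. Attach the atom $X_\rho(\tau,\pi^{k-j}e)$ to the point, and $Y_\rho(\epsilon,\pi^{k-j}w)$ to the line. Formula (12) becomes
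$$h(Y,X)=2k-j+\operatorname{val}(e-w-\delta t),\tag{13}$$
with the valuation now taken in $\mathfrak o_j$. Conversely, all atoms of the forms $X_\rho$ and $Y_\rho$ are attached to points and lines in this way.

Say that a nonempty integer matrix $V$ is *realised over $\mathfrak o_j$* if there are points and lines with $\operatorname{val}(e_a-w_b-\delta_bt_a)=V_{ab}$ for all $a,b$.

**Proposition 5.1.** *Fix $V$ and $k\ge3j$. For every large $n$ there is a finite set $\mathcal D\subset\mathbb Z[T]$ with the following property. For every $\mathfrak o$ with $q>2$, the matrix $V$ is realised over $\mathfrak o_j$ if and only if $D(q)\in\operatorname{cd}\mathrm{GL}_n(\mathfrak o_k)$ for some $D\in\mathcal D$.*

*Proof.* To each realisation we attach a set of regular atoms whose size is bounded in terms of $V$. We then show that any family of atoms with the same ranks and the same values of $h$, over any $\mathfrak o'_k$, realises $V$ over $\mathfrak o'_j$. Only finitely many lists of ranks and $h$-matrices can occur, so Theorem 3.2 finishes the proof.

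*The family.* Take $\rho=\mathbf 1$. Include $\mathbf 1$, a rank-one atom $a$ with $\nu(a)=j$, and the atoms of all points and lines, including the auxiliary ones added below. By closeness and (10), every line atom $Y$ satisfies
$$\nu(Y)\ge k-j,\qquad h(a,Y)\ge2j.\tag{14}$$
If $k>3j$, the same argument gives $h(b,Y)=2j$ for every rank-one $b$ with $\nu(b)=j$.

Through each point add a line with $h(c,Y)=2j$, where $c=a$ if $k>3j$, and $c=\mathbf 1$ if $k=3j$. In the first case any line will do. In the second we need $w+\delta^2=e-\delta t+\delta^2$ to be a unit, which is possible because $q>2$. By (10), the point atom $X$ then satisfies $h(c,X)\ge3j$.

If $k>3j$, also connect each line $L$ to a fixed line $L_0$ of the configuration. To do so, choose points on $L$ and $L_0$ whose $t$-coordinates are units, distinct modulo $\pi$. Add these two points and the line joining them.

At each such point, Hensel's lemma solves $\delta t-\pi^{k-3j}\delta^2=e$ for $\delta$. By (11), its atom is $X=\mathbf 1*\epsilon*b$ with $\nu(b)=j$. Add $b$ to the family. Note that $h(b,X)=k$.

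*Matching families.* Suppose atoms $\tilde X$ over $\mathfrak o'_k$ have the same ranks and the same values of $h$. Twist them so that $\tilde{\mathbf 1}=\mathbf 1$. Every member of our family has $h(\mathbf 1,\cdot)>0$. So Lemmas 4.1 and 4.3(1) show that all the $\tilde X$ are regular. Also $\nu(\tilde a)=j$.

Let $Y$ be a line atom, and let $\omega_Y$ be the central character of $\tilde Y$. Since $\nu(\tilde Y)\ge k-j\ge m'$, we can write $\tilde Y=[x(x-u),\theta]$, with $\kappa_{\tilde Y}$ trivial on multiples of $\pi^j$. So $\tilde Y$ is close to $\mathbf 1*\omega_Y$. Now (10) and (14) give
$$j+\nu(\omega_Y/\tilde a)\ge2j.$$
Thus $\omega_Y\in U_j$, and $u\equiv0\pmod{\pi^j}$. The elements $1+y(x-u)$ multiply by the rule $y+y'-uyy'$. Hence $\kappa_{\tilde Y}$ is an additive character of $\mathfrak o'_j$, and
$$\tilde Y=(\mathbf 1*\omega_Y)\,\eta_w\quad\text{for some }w.$$

Let $X$ be a point on $Y$. Then $h(Y,X)=2k$, so Lemma 4.2 gives $\tilde X=\tilde Y*z$ for some $z$. Choose $Y$ with $h(c,Y)=2j$. Since $h(c,X)\ge3j$, formula (10) gives $\nu(z/\tilde c)\ge j$. Thus $z\in U_j$.

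We claim that all the $\omega_Y$ are congruent modulo $U_{k-2j}$. For $k=3j$ this is already proved. For $k>3j$, let $Y_1,Y_2$ pass through one of the connecting points $X$, with associated atom $b$. Write $\tilde X=\tilde Y_1*z_1=\tilde Y_2*z_2$. Since $h(b,X)=k$ and $h(b,Y_i)=2j$, formula (10) gives $z_i/\tilde b\in U_{k-2j}$. Central characters give $\omega_{Y_1}z_1=\omega_{Y_2}z_2$. The claim follows because the connecting points link all the lines.

Finally twist everything by $\rho=\omega_{Y_0}^{-1}$, for one line $Y_0$. Each $\tilde Y$ takes the form $Y_\rho(\epsilon,w)$. By (11), each $\tilde X$ takes the form $X_\rho(\tau,e)$. Formula (13) now realises $V$ over $\mathfrak o'_j$. ∎

## 6. Proofs of the main results

### Proof of Theorem C

Over a local ring, points and lines of the projective plane are unimodular vectors and covectors, up to units. We first recall von Staudt's construction. It gives a finite system of conditions "$\langle P,L\rangle=0$" and "$\langle P,L\rangle$ is a unit" that is solvable exactly when $\Gamma$ maps to the ring.

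Start with four points in general position modulo the maximal ideal, together with their joining lines. This fixes coordinates, and the configuration contains the coordinate triangle. Represent an unknown $a$ by the affine point $(a,0)$.

Joins and meets construct in turn the lines $x=a$ and $y=a$, the points $(0,a)$ and $(1,a)$, and the point at infinity of slope $a$. They then construct the line $y=ax+c$ and the point $(b,ab+c)$. Each join or meet involves two elements that are distinct modulo the maximal ideal, so it is uniquely determined. Requiring the last point to lie on $y=d$ imposes $ab+c=d$. Finitely many relations of this form, with the constants $0$ and $1$, present $\Gamma$.

*The case of large $q$.* Let the system have at most $q_0$ points and at most $q_0$ lines, and suppose $q>q_0$. Given a solution over $\mathfrak o_j$, choose a point of $\mathbb P^2(\mathbb F_q)$ that avoids the reductions of all its points and lines. Then choose a line through this point that avoids the reductions of all the points.

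After a change of coordinates, every point of the solution has the form $(t:e:1)$, and every line has the form $(-\delta:1:-w)$. So the system is solvable exactly when one of finitely many matrices $V$ is realised over $\mathfrak o_j$. Proposition 5.1 proves the assertion for $k\ge3j$.

*The general case.* Lift a solution over $\mathfrak o_j$ to points $P=(x,y,z)$ and lines $L=(a,b,c)$ over $\mathfrak o$, with $\operatorname{val}z\le j$ and $\operatorname{val}b\le j$. Put
$$t=\pi^jx/z,\qquad e=\pi^{2j}y/z,\qquad\delta=-\pi^ja/b,\qquad w=-\pi^{2j}c/b.$$
These elements are integral, and
$$e-w-\delta t=\pi^{2j}\langle P,L\rangle/(bz).$$
Let $V$ be the matrix they realise over $\mathfrak o_{3j}$. Only finitely many matrices arise, as $\mathfrak o$ and the solution vary.

Suppose such a $V$ is realised over $\mathfrak o'_{3j}$. Lift the realisation to $\mathfrak o'$. Over the fraction field, form the vectors and covectors
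$$\pi'^{\,\operatorname{val}z-j}\,(t',e',1),\qquad\pi'^{\,\operatorname{val}b-j}\,(-\delta',1,-w').$$
Their pairings are integral. Truncated at $j$, they have the same valuations as the original pairings $\langle P,L\rangle$.

In particular, the pairing matrix of the coordinate triangle is invertible over $\mathfrak o'$. In the basis formed by its three points, all the vectors and covectors are therefore integral. They are unimodular, since each has a unit pairing with some member of the triangle. So they solve the system over $\mathfrak o'_j$. Proposition 5.1, with $3j$ in place of $j$, completes the proof. ∎

### Proof of Theorem B

Apply Theorem C with $\Gamma=\mathfrak o_j$ and with $\Gamma=\mathfrak o'_j$. We obtain ring homomorphisms in both directions.

If $p=0$ in one of the two rings, the same holds in the other, and both are $\mathbb F_q[t]/t^j$. Otherwise the two valuations of $p$ divide each other, so the homomorphisms send uniformisers to uniformisers. They are bijective on residue fields, hence surjective, and the rings have the same order. So $\mathfrak o_j\cong\mathfrak o'_j$.

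If this holds for all $j$, the finite nonempty sets of isomorphisms $\mathfrak o_j\to\mathfrak o'_j$ have a nonempty inverse limit. Hence $\mathfrak o\cong\mathfrak o'$. ∎

### Proof of Theorem A

For $k\ge18$, apply Theorem C with $\Gamma=\mathbb F_p$ and $j=2$.

Now let $p\ge5$ and $k\ge6$. Let $V$ be the matrix realised over $\mathbb F_p[t]/t^2$ by all points and lines with coordinates in $\mathbb F_p$. Its entries are $0$ and $2$. By Proposition 5.1 it suffices to show that $V$ is not realised over $\mathbb Z/p^2$.

Suppose it is. Distinct points are separated by a line, so they have distinct reductions modulo $p$. The same holds for lines. We thus obtain a lift to $\mathbb Z/p^2$ of every point and every line over $\mathbb F_p$, preserving all incidences.

Write the lift of a point as $(t^p+pt_1,\ e^p+pe_1)$, and that of a line as $(\delta^p+p\delta_1,\ w^p+pw_1)$. Put $c(w,z)=((w+z)^p-w^p-z^p)/p$. Whenever $e=w+\delta t$, we get in $\mathbb F_p$
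$$c(w,\delta t)=(w_1+\delta_1t)+(\delta t_1-e_1).$$
Multiply by $ew^{p-3}$ and sum over all incident pairs.

For a fixed line, the first bracket gives a polynomial in $t$ of degree at most $2<p-1$. For a fixed point, the second gives a polynomial in $\delta$ of degree at most $p-2$. So the right side sums to zero.

On the left, $(w+z)w^{p-3}c(w,z)$ is homogeneous of degree $2p-2$ and divisible by $wz$. After substituting $z=\delta t$, only the monomial $w^{p-1}z^{p-1}$ has a nonzero sum. Its coefficient is $1+\frac{p-1}2$, which is nonzero in $\mathbb F_p$. This is a contradiction. ∎

### Proof of Corollary D

Apply the last part of Theorem C with $j=1$ and $\Gamma=\mathbb Z[x]/(x^3-2)$. Up to finitely many primes, the union over $D\in\mathcal D$ of the sets in the corollary is the set of primes modulo which $2$ is a cube.

No cyclotomic field contains $\sqrt[3]2$. By Chebotarev's theorem, for every $M$ there are infinitely many primes $p\equiv1\pmod{3M}$ modulo which $2$ is a cube, and infinitely many modulo which it is not. So this finite union is not defined by congruences, and neither is at least one of its members. ∎
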